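\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rq}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\crea}{\varepsilon^+}
\newcommand{\anni}{\varepsilon^-}
\newcommand{\La}{\Lambda}

\title{The lent particle method and the local limit\\ of the planar travelling salesman tour}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the shortest tour through $n$ independent uniform points of a planar convex domain
has a local limit: after rescaling by $\sqrt n$, the empirical law of the tour seen from its
points converges almost surely. All tours of asymptotically minimal length have the same limit. In
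particular edge lengths, turning angles and neighbour ranks have limiting distributions, and for
the shortest tour in the square the sum of the squared edge lengths tends to a constant. The proof
lends a particle next to a point of the sample and recovers the tour from the singularities of the
insertion cost.
\end{abstract}

\noindent{\bf AMS subject classifications:} Primary 60D05, 60G55; secondary 60H07, 90C27.\\
{\bf Keywords:} Travelling salesman problem, Local weak convergence, Poisson functionals, Lent
particle method, Imry--Ma argument.

\section{Introduction}

Our purpose is to show that the shortest tour through many random points of the plane has a
well-defined local shape. Choose one of the points at random, rescale so that the density is one,
and look at the surrounding cloud together with the next steps of the tour. We prove that the law
of this picture converges. The limit depends neither on the domain nor on exact optimality.

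The {\it length} of the tour is well understood. It obeys the law of large numbers of
Beardwood--Halton--Hammersley \cite{BHH}, the order of its fluctuations was found by
Rhee--Talagrand \cite{RT} and Rhee \cite{Rhee}, and Su \cite{Su} has recently proved a central
limit theorem. Much less is known about the {\it tour}. There are a priori bounds on its edges
(Snyder--Steele \cite{SS}, D'Achille--Mattesini--Trevisan \cite{DMT}), results on local
configurations that force its behaviour (Frieze--Pegden \cite{FP}), and simulations of local
statistics such as neighbour ranks (Percus--Martin \cite{PM}). To our knowledge, even the
convergence of the histogram of its edge lengths has remained open.

Three routes lead to limit theorems of this kind in other problems. The first is the objective
method of Aldous--Steele \cite{AS2}. For the minimal spanning tree, a local rule decides whether an
edge is present, and this gives the limit of all local statistics, among them the sum of the
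squared edge lengths (Aldous--Steele \cite{AS1}). No such rule is known for the tour.

The second is available in mean-field models, whose tree-like structure allows exact computations
(Aldous \cite{Ald}, W\"astlund \cite{Wast}). It does not apply in the plane.

The third is subadditivity (see Steele \cite{Steele}). One adds to the length $\delta$ times the
statistic to be studied. The limiting cost is concave in $\delta$, so the statistic converges at
every value of $\delta$ outside a countable set. But the value of interest is $\delta=0$, and one
has to exclude that it is exceptional, that is, that two phases with different local statistics
coexist.

We follow the third route, and exclude coexistence by the lent particle method of Bouleau--Denis
\cite{BD}: add a particle to a Poisson configuration, differentiate in its position, and take it
back. We lend the particle very close to an existing point $x$. It then enters one of the two edges
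at $x$, and the gradient of its cost jumps across the bisector of these edges. Different pairs of
neighbours have different bisectors, so the jumps survive averaging. Hence the {\it mean} insertion
cost determines the law of the two edges at $x$. Lending further particles carries this information
along the tour, one step at a time. The energy image density property guarantees that a lent
particle rarely disturbs the tour in any other way.

It remains to know that the mean insertion cost is the same in every phase. This is where the
dimension is used, through the argument of Imry--Ma \cite{IM} and Aizenman--Wehr \cite{AW} (see
Dario--Harel--Peled \cite{DHP} for a general form). Part 3 is a short martingale version of that
argument. We claim no novelty for its principle, and a comparison of boundary effects is also the
basis of \cite{Su}. The cutting lemma of Part 2 is in essence due to Karp \cite{Karp}, and the
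insertion of points close to existing ones was used by Rhee \cite{Rhee} to bound fluctuations from
below. The new step is the reconstruction of the tour in Part 4.\\

{\it \noindent Contents

1. Introduction

2. The tour seen from one of its points

3. The fluctuations of a small reward

4. Reading the tour with lent particles

5. From one square to the whole sample

6. Examples.}

\section{The tour seen from one of its points}

\subsection{Notation and main result}

Let $\Omega$ be the space of locally finite subsets of $\R^2$, and let $\eta$ be a Poisson process
on $\R^2$ with Lebesgue intensity. We write $B(x,r)$ for the closed disc, $\omega-x$ for the
translate of $\omega$, $\crea_z\omega=\omega\cup\{z\}$ and $\anni_z\omega=\omega\setminus\{z\}$. A
lent particle is taken back by the Mecke formula (\cite[Chap.~4]{LP}): for $f$ non-negative, or
such that either side converges absolutely,
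\begin{equation}\label{mecke}
\E\int f(\crea_z\eta,z)\,dz=\E\sum_{z\in\eta}f(\eta,z).
\end{equation}

A {\it tour} $\gamma$ of a finite set $X$ is a cyclic ordering of $X$, up to reversal. Its
Euclidean length is $|\gamma|$, and $T(X)$ is the minimal length, with $T(\emptyset)=0$. For
$k\ge1$, a {\it $k$-segment} of $\gamma$ is a sequence $(x_0,\dots,x_k)$ of distinct points that
are consecutive in one of the two directions. If $\#X\ge k+2$, each point starts exactly two
$k$-segments.

\begin{Def}
An observable is a bounded Borel function $\varphi(\omega;y_1,\dots,y_k)$ on $\Omega\times(\R^2)^k$
which, for some $R$, depends on $\omega$ only through $\omega\cap B(0,R)$. For a tour $\gamma$ of
$X$ we put
\[
\Phi(\gamma)=\sum_{(x_0,\dots,x_k)}\varphi(X-x_0;\,x_1-x_0,\dots,x_k-x_0),
\]
the sum being over the $k$-segments of $\gamma$.
\end{Def}

Let $D\subset\R^2$ be a bounded open convex set of area $1$, let $U_1,U_2,\dots$ be independent and
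uniform in $D$, and let $X_n=\{\sqrt nU_1,\dots,\sqrt nU_n\}$. Then $T(X_n)$ is of order $n$, and
$T(X_n)\le C_Dn$ surely (see \cite{Steele}).

\begin{Th}\label{main}
There is a probability measure $\mu$ on the pairs $(\omega;(y_j)_{j\ge1})$, not depending on $D$,
with the following property. For each observable $\varphi$, almost surely, every sequence of tours
$\gamma_n$ of $X_n$ such that $|\gamma_n|-T(X_n)=o(n)$ satisfies
\[
\lim_{n\to\infty}\frac{\Phi(\gamma_n)}{2n}=\mu(\varphi).
\]
Under $\mu$ the configuration $\omega$ has the law of $\eta\cup\{0\}$, and the $y_j$ are distinct
points of $\omega\setminus\{0\}$. The measure $\mu$ is invariant under the linear isometries of
the plane.
\end{Th}

The proof is completed in Part 5.

\subsection{Rewarding a local pattern}

Until Part 5 we fix an observable satisfying the following condition.

\medskip
\noindent\underline{Truncation hypothesis} (T). We have $R\ge2$, $0\le\varphi\le1$, and there is
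$M$ such that $\varphi=0$ unless $\max_j|y_j|\le R$ and $\#(\omega\cap B(0,R))\le M$.
\medskip

The segments starting in a given unit square then contribute at most $2M$ to $\Phi(\gamma)$.
Moreover an edge belongs to at most $2k$ segments, and a point to at most $2k+2$. So there is a
constant $K=K(k,R,M)$ such that, for all tours:
\begin{itemize}
\item[(T1)] the segments starting within distance $R$ of a square of side $\ell\ge1$ contribute at
most $K\ell^2$, and those starting within distance $R$ of its boundary at most $K\ell$;
\item[(T2)] inserting a new point in an edge changes $\Phi$ by at most $K$;
\item[(T3)] replacing two edges by two others changes $\Phi$ by at most $K$.
\end{itemize}
For $\delta\ge0$ we define the cost of a tour and the minimal cost of a set by
\[
H_\delta(\gamma)=|\gamma|-\delta\Phi(\gamma),\qquad F_\delta(X)=\min_\gamma H_\delta(\gamma),
\]
so that $F_0=T$. A minimizer is chosen by a fixed measurable and translation invariant rule. A tour
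of $X$ is {\it $s$-optimal} if $H_\delta(\gamma)\le F_\delta(X)+s$.

\subsection{Cutting along a square}

\begin{Le}\label{cut}
Let $Q$ be a closed square of side $\ell$, and $X$ a finite set that meets $Q$ but not
$\partial Q$. Let $\gamma$ be a tour of $X$, and $|\gamma|_Q$ the length of the part of this
polygon lying in $Q$.

a) There is a tour $\gamma_Q$ of $X\cap Q$ with $|\gamma_Q|\le|\gamma|_Q+8\ell$, which contains
every edge of $\gamma$ having both ends in $Q$.

b) For every non-empty finite subset $Y$ of the interior of $Q$, there is a tour of
$(X\setminus Q)\cup Y$ of length at most $|\gamma|-T(X\cap Q)+T(Y)+17\ell$, which contains every
edge of $\gamma$ that does not meet $Q$.
\end{Le}
\begin{proof}
The case $X\subset Q$ is obvious. Otherwise the polygon splits into finitely many arcs, alternately
inside and outside $Q$. Their ends, counted with multiplicity, are an even number of points of
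$\partial Q$. Join consecutive ends along $\partial Q$, and double every second of these boundary
arcs. This uses a length at most $8\ell$ and gives each end degree three.

Adding the inner arcs we get a connected multigraph with all degrees equal to four. List the points
of $X\cap Q$ in the order of an Euler circuit. By the triangle inequality this tour satisfies a).

Adding the outer arcs instead, we get a circuit of length at most $|\gamma|-|\gamma|_Q+8\ell$ which
covers $X\setminus Q$ and $\partial Q$. Attach to it a shortest tour of $Y$ by a round trip of
length at most $\ell$, and list the points in the order of their first visit. Since
$T(X\cap Q)\le|\gamma|_Q+8\ell$ by a), this proves b).
\end{proof}

\subsection{Long edges}

Let $\gamma$ be $s$-optimal with $s+K\delta\le1$, and orient it. For two distinct oriented edges
$(a,b)$ and $(t,t')$, replacing them by $\{a,t\}$ and $\{b,t'\}$ gives a tour (the classical 2-opt
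move). So by (T3)
\begin{equation}\label{twoopt}
|a-b|+|t-t'|\le|a-t|+|b-t'|+1 .
\end{equation}

\begin{Le}\label{tail}
There are constants $c,C>0$ with the following property. Let $\La$ be a square of side at least
$C$, let $x\in\La$ and $r>0$. Outside an event of probability at most $Ce^{-cr}$, which depends
only on $\eta\cap\La\cap B(x,r)$, no tour of $\crea_x(\eta\cap\La)$ satisfying \eqref{twoopt} has
an edge at $x$ of length $r$ or more.
\end{Le}
\begin{proof}
For non-zero vectors $u,v$ making an angle $\psi$, we have
\begin{equation}\label{angle}
|u|+|v|-|u-v|=\frac{2|u||v|(1+\cos\psi)}{|u|+|v|+|u-v|}\ge\frac12\min(|u|,|v|)\,(1+\cos\psi).
\end{equation}
Put $h=10^4$. Call an open disc of radius $10h$ a {\it trap} if it contains exactly three points of
the configuration, lying within distance $1$ of the three vertices of an equilateral triangle of
side $h$ with the same centre as the disc.

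a) We claim that, for a suitable $r_0$, no edge $(a,b)$ of a tour satisfying \eqref{twoopt} passes
within $100h$ of the centre of a trap while both its ends are at distance at least $r_0$ from that
centre.

Suppose that it does. Let $t$ be a point of the trap and $t'$ its successor. If $r_0$ is large,
then $|a-t|+|t-b|\le|a-b|+1$, and the direction of $b-t$ is within $1^\circ$ of that of $b-a$. By
\eqref{twoopt},
\[
|b-t|+|t'-t|-|b-t'|\le2 .
\]
As $|t'-t|\ge h-2$, inequality \eqref{angle} shows that the direction of $t'-t$ is within $3^\circ$
of that of $a-b$. This holds for each of the three points, and it cannot hold for two sides of the
triangle. So two points $t_1,t_2$ of the trap have their successors outside the disc. The vectors
$u_i=t_i'-t_i$ have length at least $9h$ and make an angle at most $6^\circ$. Then \eqref{angle}
gives $|u_1|+|u_2|-|u_1-u_2|>8h$. But \eqref{twoopt} bounds the same quantity by
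$2|t_1-t_2|+1\le2h+5$. This proves the claim.

b) Place disjoint discs of radius $10h$ inside $\La$, with centres on a grid, so that every point
of $\La$ is within $50h$ of a centre. They are traps independently, with a fixed positive
probability. We may assume that $r$ is large. Choose $O(r)$ points $b_i$ forming a $1$-net of
$\La\cap\partial B(x,r)$. For each $i$, at least $c'r$ of the discs have their centre within $50h$
of the middle third of $[x,b_i]$. These discs lie in $B(x,r)$ and do not contain $x$. Except with
probability $O(re^{-c''r})$, there is a trap among them for every $i$. An edge at $x$ of length at
least $r$ passes within distance $1$ of some $b_i$, and is therefore excluded by a).
\end{proof}

\section{The fluctuations of a small reward}

We show here that a reward of size $\delta=A/L$ changes the minimal cost in a square of side $L$ by
an amount whose fluctuations are $o(L)$. We start with a statement on martingales.

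\begin{Le}\label{mart}
Let $v_j$ be the supremum of $4^{-j}\,\E(M_{4^j}-M_0)^2$ over all martingales
$(M_i)_{0\le i\le4^j}$ such that
\begin{equation}\label{holder}
|M_{(i+1)4^h}-M_{i4^h}|\le2^h\qquad(0\le h\le j,\quad0\le i<4^{j-h}).
\end{equation}
Then $v_j\to0$.
\end{Le}
\begin{proof}
Take such a martingale of length $4^{j+m}$, and put $\xi_i=2^{-j}(M_{i4^j}-M_{(i-1)4^j})$ for
$1\le i\le4^m$. Then $|\xi_i|\le1$. Let $\sigma_i^2$ be the conditional variance of $\xi_i$ given
the past at time $(i-1)4^j$. Conditionally on any event of that past, the $i$-th piece is a
martingale of length $4^j$ satisfying \eqref{holder}. Hence $\sigma_i^2\le v_j$ a.s. It follows
that $v_{j+m}\le v_j\le1$, so $v_j$ decreases to a limit $v$.

Now take $m=j$, and for each $j$ choose a martingale of length $4^{2j}$ within $1/j$ of the
supremum. The variable $4^{-j}\sum_i\sigma_i^2$ is at most $v_j$ and its mean tends to $v$, so it
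tends to $v$ in $L^1$. By the martingale central limit theorem (\cite[Chap.~3]{HH}: uniformly small
increments, and a sum of conditional variances tending in probability to a constant),
$2^{-j}\sum_i\xi_i$ converges in law to $\mathcal N(0,v)$. But $|2^{-j}\sum_i\xi_i|\le1$ by
\eqref{holder}. Therefore $v=0$.
\end{proof}

From now on $L$ runs through the powers of $4$, and $\La=[0,L]^2$. We fix $A>0$ and put
\[
G=F_{A/L}-T .
\]

\begin{Pro}\label{var}
$\Var G(\eta\cap\La)=o(L^2)$ as $L\to\infty$.
\end{Pro}
\begin{proof}
Let $Q\subset\La$ be a square of side $\ell\ge1$. Let $\tau$ be a finite set disjoint from $Q$, and
let $Y,Y'$ be non-empty finite subsets of the interior of $Q$. Apply Lemma \ref{cut} b) to a
minimizer for $\tau\cup Y$. A segment with $\varphi>0$ which starts at distance more than $R$ from
$Q$ is kept, with the same value of $\varphi$. As $\varphi\ge0$, (T1) gives
\[
F_\delta(\tau\cup Y')-T(Y')\le F_\delta(\tau\cup Y)-T(Y)+17\ell+K\delta\ell^2 .
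\]
We use this with $\delta=A/L$ and with $\delta=0$, and also with $Y$ and $Y'$ exchanged. Since
$\ell\le L$, we get
\begin{equation}\label{osc}
|G(\tau\cup Y)-G(\tau\cup Y')|\le(34+AK)\,\ell .
\end{equation}

Write $L=4^j$, and divide $\La$ into $4^j$ cells of side $2^j$. Condition on the event
$\mathcal N$ that no cell is empty. The cells remain independent. Number them recursively, quadrant
by quadrant, so that each block of indices in \eqref{holder} is a square of side $2^{h+j}$. Let
$M_i$ be the conditional expectation of $G$ given the first $i$ cells. By independence and
\eqref{osc}, $M/((34+AK)2^j)$ satisfies \eqref{holder}. Hence
\[
\Var(G\mid\mathcal N)\le(34+AK)^2\,v_j\,L^2 .
\]
Finally $\bbP(\mathcal N^c)\le Le^{-L}$, and $|G|\le AKL$ by (T1), so the conditioning may be
removed.
\end{proof}

Let $V$ be uniform in $[\sqrt L,L-\sqrt L]^2$ and independent of $\eta$, and let $\La_V=\La-V$. Any
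given bounded set is contained in $\La_V$ when $L$ is large.

\begin{Cor}\label{weak}
Let $S(\eta)$ be centred and square integrable, and depend only on the trace of $\eta$ on a bounded
set. Then $\E[G(\eta\cap\La_V)\,S(\eta)]\to0$.
\end{Cor}
\begin{proof}
Let $\La'$ be the range of $V$. By translation invariance the expectation equals
\[
|\La'|^{-1}\,\E\Big[G(\eta\cap\La)\int_{\La'}S(\eta-u)\,du\Big].
\]
The integral is centred. Its variance is $O(L^2)$, because $S(\eta-u)$ and $S(\eta-u')$ are
independent when $|u-u'|$ exceeds a constant. We conclude by the Cauchy--Schwarz inequality and
Proposition \ref{var}.
\end{proof}

\section{Reading the tour with lent particles}

\subsection{Rigid points}

We call a point $x\in X$ {\it $s$-rigid} if it has the same pair of neighbours in all $s$-optimal
tours of $X$.

\begin{Le}\label{rigid}
There is a non-decreasing function $\kappa$, with $\kappa(t)\to0$ as $t\to0$, such that for every
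large square $\La_0$, every unit square $W\subset\La_0$, and $s+K\delta\le1$,
\[
\E\,\#\{x\in\eta\cap W:\ x\mbox{ is not $s$-rigid in }\eta\cap\La_0\}\le\kappa(s+2K\delta).
\]
\end{Le}
\begin{proof}
Put $X=\eta\cap\La_0$. By \eqref{mecke}, the left-hand side is the probability that a particle $x$,
lent uniformly in $W$, is not $s$-rigid in $\crea_xX$.

For a pair $P=\{a,b\}$ let $f_P(x)=|x-a|+|x-b|$. The tours of $\crea_xX$ in which $x$ has the
neighbours $P$ arise by inserting $x$ in the edge $P$ of a tour of $X$. By (T2), their minimal cost
is within $K\delta$ of $f_P(x)+c_P$, where $c_P$ depends on $X$ but not on $x$. Suppose that $x$ is
not $s$-rigid and that the event of Lemma \ref{tail} does not occur. Then there are two different
pairs $P,P'$ of points of $\eta$, within distance $r$ of $W$, such that
\[
|f_P(x)-f_{P'}(x)+c_P-c_{P'}|\le t,\qquad t=s+2K\delta .
\]

The function $f=f_P-f_{P'}$ is Lipschitz, and analytic outside $P\cup P'$. It is not constant,
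since it is not differentiable at a point of $P\setminus P'$. So its carr\'e du champ
$|\nabla f|^2$ is positive almost everywhere. By the energy image density property for real
functions (\cite[Chap.~I \S7]{BH}), the image under $f$ of the Lebesgue measure on $W$ is
absolutely continuous. Consequently
\[
g_{P,P'}(t)=\sup_{c\in\R}\big|\{x\in W:|f(x)-c|\le t\}\big|\longrightarrow0\qquad(t\to0).
\]
We may therefore take
\[
\kappa(t)=\inf_{r>0}\Big(Ce^{-cr}+\E\min\Big(1,\sum_{P\ne P'}g_{P,P'}(t)\Big)\Big),
\]
where the sum is over the pairs of points of $\eta$ within distance $r$ of $W$. This function
depends on neither $\La_0$ nor $W$, and tends to $0$ by dominated convergence.
\end{proof}

\subsection{Lending a particle next to a point}

For $x\in X$ and $z\notin X$, the increase in length caused by inserting $z$ in an edge $\{x,a\}$
is
\[
\iota_a=|z-a|+|z-x|-|x-a|\in[0,2|z-x|].
\]
By (T2) we always have
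\begin{equation}\label{crude}
|F_\delta(\crea_zX)-F_\delta(X)|\le2|z-x|+K\delta .
\end{equation}

\begin{Le}\label{lend}
Let $\#X\ge4$, $|z-x|\le r$ and $s=4r+4K\delta$. Assume that $x$ is $s$-rigid in $X$, with
neighbours $a$ and $b$. Then every minimizer $\gamma'$ for $\crea_zX$ is obtained by inserting $z$
in one of the edges $\{x,a\}$, $\{x,b\}$ of an $s$-optimal tour of $X$. If this edge is $\{x,a\}$,
then $\iota_a\le\iota_b+2K\delta$. Moreover
\[
|F_\delta(\crea_zX)-F_\delta(X)-\min(\iota_a,\iota_b)|\le K\delta .
\]
\end{Le}
\begin{proof}
Inserting $z$ in a minimizer for $X$ gives
\begin{equation}\label{upper}
H_\delta(\gamma')\le F_\delta(X)+\min(\iota_a,\iota_b)+K\delta\le F_\delta(X)+2r+K\delta .
\end{equation}
We can return from $\gamma'$ to a tour of $X$ in two ways. Let $\gamma_1$ be obtained by deleting
$z$. Let $\gamma_2$ be obtained by deleting $x$ and then moving $z$ to the position $x$. By (T2)
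and the triangle inequality,
\[
H_\delta(\gamma_1)\le H_\delta(\gamma')+K\delta,\qquad
H_\delta(\gamma_2)\le H_\delta(\gamma')+2r+3K\delta .
\]
So both tours are $s$-optimal, and $x$ has the neighbours $a,b$ in both. If $x$ and $z$ were not
adjacent in $\gamma'$, each of them would be adjacent to $a$ and $b$, and $\gamma'$ would contain a
cycle of four points. This is impossible. Hence $\gamma'$ arises from $\gamma_1$ by insertion in an
edge at $x$, say $\{x,a\}$. Then $H_\delta(\gamma')\ge F_\delta(X)+\iota_a-K\delta$, and comparison
with \eqref{upper} gives the two inequalities.
\end{proof}

We shall take $z=x+rv$ with $|v|<1$. Put $u_a=(a-x)/|a-x|$, and let $\varrho(x)$ be the distance
from $x$ to the rest of the configuration. Expanding $|z-a|$ gives
\begin{equation}\label{taylor}
0\le\frac{\iota_a}r-\big(|v|-v\cdot u_a\big)\le\frac r{2\varrho(x)} .
\end{equation}
For bounded $W$ we have $\E\sum_{x\in\eta\cap W}\varrho(x)^{-1}<\infty$.

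Thus, to first order, the particle chooses its edge according to the sign of $v\cdot(u_a-u_b)$.
Almost surely, for every $x\in\eta$,
\begin{equation}\label{generic}
\mbox{the vectors $u_a-u_b$, for the pairs $\{a,b\}\subset\anni_x\eta$, are non-zero and pairwise
non-parallel.}
\end{equation}
Indeed, in terms of polar angles around $x$, a failure means that $\theta_a=\theta_b$ or
$\theta_a+\theta_b=\theta_{a'}+\theta_{b'}$ modulo $2\pi$. These relations have probability zero by
\eqref{mecke}. The next lemma is the reason why averaging loses no information.

\begin{Le}\label{jump}
Let $(e_i)$ be a countable family of non-zero, pairwise non-parallel vectors, and let $(c_i)$ be an
absolutely summable family of scalars or of vectors. If $\sum_ic_i\1_{\{v\cdot e_i>0\}}$ coincides,
for almost every $v$ in the unit disc, with a function that is continuous off the origin, then all
the $c_i$ vanish.
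\end{Le}
\begin{proof}
Take $v_0\ne0$ in the open disc, orthogonal to $e_i$. By dominated convergence the sum of the other
terms is continuous at $v_0$, whereas the $i$-th term jumps by $c_i$.
\end{proof}

\subsection{The limiting probabilities of segments}

For distinct points $x_0,\dots,x_m$ of $\eta$, let
\[
p_L(\eta;x_0,\dots,x_m)=\bbP\big((x_0,\dots,x_m)\mbox{ is a segment of the shortest tour of }
\eta\cap\La_V\ \big|\ \eta\big).
\]
Define $q_L$ in the same way with the minimizer of $H_{A/L}$. These functions take values in
$[0,1]$. We regard them as elements of $L^\infty(\mathcal C_m)$, where the $\sigma$-finite measure
$\mathcal C_m$ is given by
\[
\int\psi\,d\mathcal C_m=\E\sum_{x_0,\dots,x_m\in\eta\ \rm distinct}\psi(\eta;x_0,\dots,x_m).
\]
We choose once and for all a sequence of values of $L$ along which $p_L$ has a weak$^*$ limit $p$
for every $m\ge1$. It depends on neither $\varphi$ nor $A$. Given $\varphi$ and $A$, we extract a
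subsequence along which $q_L$ also has a weak$^*$ limit $q$ for every $m$. All limits in $L$ are
now taken along this subsequence.

No mass is lost in these limits. Let $W$ be bounded. An $m$-segment which meets $W$ and leaves its
$r$-neighbourhood has an edge of length at least $r/m$ with an end in that neighbourhood. By Lemma
\ref{tail} and \eqref{mecke}, such a segment exists with probability $O(r^2e^{-cr/m})$, uniformly
for large $L$. Also, at most $2(m+1)\#(\eta\cap W)$ segments meet $W$. Hence
\begin{equation}\label{setwise}
\int\psi\,p_L\,d\mathcal C_m\to\int\psi\,p\,d\mathcal C_m,\qquad
\int\psi\,q_L\,d\mathcal C_m\to\int\psi\,q\,d\mathcal C_m
\end{equation}
for every bounded $\psi$ which vanishes unless one of the $x_i$ lies in $W$. In particular $p$ is
invariant under reversal of the segment, and
\begin{equation}\label{consist}
\sum_bp(\eta;x_0,b)=2,\qquad\sum_bp(\eta;x_0,\dots,x_m,b)=p(\eta;x_0,\dots,x_m).
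\end{equation}
The same holds for $q$. By \eqref{consist} and Kolmogorov's extension theorem, the formula
\begin{equation}\label{defmu}
\mu(\psi)=\frac12\,\E\sum_{\substack{x_0,\dots,x_m\in\eta\ \rm distinct\\ x_0\in[0,1]^2}}
p(\eta;x_0,\dots,x_m)\,\psi(\eta-x_0;x_1-x_0,\dots,x_m-x_0)
\end{equation}
defines a probability measure $\mu$. Under $\mu$ the configuration has the law of $\eta\cup\{0\}$,
and the $y_j$ are distinct points of $\omega\setminus\{0\}$.

\subsection{The reward does not change the limit}

\begin{Pro}\label{same}
For every $m\ge1$ we have $q=p$, $\mathcal C_m$-almost everywhere.
\end{Pro}
\begin{proof}
Put $d=q-p$. Below, $\delta$ is either $0$ or $A/L$, the set $W$ is an arbitrary bounded square,
and $0<r<1/10$. Let $\mathcal R$ be the event that $\eta\cap\La_V$ has at least four points and
that all points of $\eta\cap W$ are $(4r+4K\delta)$-rigid in it. By Lemma \ref{rigid},
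\begin{equation}\label{R}
\lim_{r\to0}\ \limsup_{L\to\infty}\ \bbP(\mathcal R^c)=0 .
\end{equation}

$1^\circ$. {\it Segments of two edges.} Let $w(\omega,x,v)$ be bounded and Borel, vanish unless
$x\in W$ and $|v|<1$, and depend on $\omega$ only through $\omega\cap W$. We lend a particle at
$x+rv$ and put
\[
J_L^\delta(r)=\E\sum_{x\in\eta}\int w(\eta,x,v)\,
\frac{F_\delta\big((\crea_{x+rv}\eta)\cap\La_V\big)-F_\delta(\eta\cap\La_V)}r\,dv .
\]

Let $w_r(\omega,z)=r^{-3}\sum_{x\in\omega}w(\omega,x,(z-x)/r)$. Taking the particle back by
\eqref{mecke}, we find
\[
J_L^{A/L}(r)-J_L^0(r)=\E[G(\eta\cap\La_V)\,S],\qquad
S=\sum_{z\in\eta}w_r(\anni_z\eta,z)-\int w_r(\eta,z)\,dz .
\]
The variable $S$ satisfies the hypotheses of Corollary \ref{weak}. So for each fixed $r$,
\begin{equation}\label{J}
J_L^{A/L}(r)-J_L^0(r)\to0\qquad(L\to\infty).
\end{equation}

We now compute these quantities. On $\mathcal R$, let $a,b$ be the neighbours of $x$. By Lemma
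\ref{lend} and \eqref{taylor}, the quotient in $J_L^\delta(r)$ is within $r/\varrho(x)+K\delta/r$
of
\[
h_{a,b}(v)=|v|-\max(v\cdot u_a,v\cdot u_b).
\]
Off $\mathcal R$, it is bounded by $2+K\delta/r$, by \eqref{crude}. Using \eqref{R} and
\eqref{setwise}, we obtain
\[
\lim_{r\to0}\limsup_{L\to\infty}\Big|J_L^0(r)-
\E\sum_{x\in\eta}\int w(\eta,x,v)\sum_{\{a,b\}}p(\eta;a,x,b)\,h_{a,b}(v)\,dv\Big|=0,
\]
and the same relation for $J_L^{A/L}$ and $q$. As $W$ and $w$ are arbitrary, \eqref{J} shows that
almost surely, for every $x\in\eta$,
\[
\sum_{\{a,b\}}d(\eta;a,x,b)\,h_{a,b}(v)=0 .
\]
This holds for almost every $v$ in the unit disc, and hence for all of them by continuity, because
the coefficients are absolutely summable by \eqref{consist}. Order each pair arbitrarily. The
functions $h_{a,b}$ are uniformly Lipschitz, so we may differentiate term by term with respect to
the position $v$ of the lent particle. For almost every $v$ this gives
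\[
\sum_{\{a,b\}}d(\eta;a,x,b)\,(u_a-u_b)\,\1_{\{v\cdot(u_a-u_b)>0\}}
=\sum_{\{a,b\}}d(\eta;a,x,b)\Big(\frac v{|v|}-u_b\Big).
\]
The right-hand side is continuous off the origin. By \eqref{generic} and Lemma \ref{jump}, we get
$d=0$ for $m=2$. The case $m=1$ follows from \eqref{consist}.

$2^\circ$. {\it One more edge.} Assume that $d=0$ on $m$-segments, for some $m\ge2$. Write
$\mathbf x=(x_0,\dots,x_{m-1})$ and $a=x_{m-1}$. Let $w(\omega,\mathbf x,x,v)$ be bounded and
Borel, and vanish unless $|v|<1$ and $x_0,\dots,x_{m-1},x$ all lie in $W$. This time we ask whether
the lent particle prolongs the segment $\mathbf x$. Put
\[
I_L(r)=\E\sum_{(\mathbf x,x)}\int w(\eta,\mathbf x,x,v)\;
p_L(\crea_{x+rv}\eta;\mathbf x,x+rv)\,dv ,
\]
where the sum is over tuples of distinct points of $\eta$. Define $I_L'(r)$ likewise with $q_L$.

By \eqref{mecke}, $I_L(r)=\int\psi_r\,p_L\,d\mathcal C_m$ and
$I'_L(r)=\int\psi_r\,q_L\,d\mathcal C_m$, where
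\[
\psi_r(\omega;\mathbf x,z)=r^{-2}\sum_{x\in\omega\setminus\{x_0,\dots,x_{m-1},z\}}
w\big(\anni_z\omega,\mathbf x,x,(z-x)/r\big).
\]
This function is in $L^1(\mathcal C_m)$. By the induction hypothesis, for each fixed $r$,
\begin{equation}\label{I}
I_L'(r)-I_L(r)\to0\qquad(L\to\infty).
\end{equation}

On the other hand, let $\gamma$ and $\gamma'$ be the minimizers before and after lending $z=x+rv$.
On $\mathcal R$, Lemma \ref{lend} shows that $\gamma'$ is obtained by inserting $z$ next to $x$ in
a tour which gives every point of $\eta\cap W$ the same neighbours as $\gamma$. Therefore
$(\mathbf x,z)$ is a segment of $\gamma'$ if and only if two conditions hold: $(\mathbf x,x,b)$ is
a segment of $\gamma$ for some $b$, and $z$ is inserted in $\{x,a\}$ rather than in $\{x,b\}$. By
Lemma \ref{lend} and \eqref{taylor}, the second condition is equivalent to $v\cdot(u_a-u_b)>0$,
unless
\[
|v\cdot(u_a-u_b)|\le r/\varrho(x)+2K\delta/r .
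\]
The contribution of these exceptional $v$ tends to $0$ as $L\to\infty$ and then $r\to0$. To see
this, restrict $b$ to a bounded set by the estimate preceding \eqref{setwise}, and use dominated
convergence together with $u_a\ne u_b$. The contribution of $\mathcal R^c$ also tends to $0$, by
\eqref{R} and because $\#(\eta\cap W)$ has all moments. With \eqref{setwise} we obtain
\[
\lim_{r\to0}\limsup_{L\to\infty}\Big|I_L(r)-\E\sum_{(\mathbf x,x)}\int w(\eta,\mathbf x,x,v)
\sum_bp(\eta;\mathbf x,x,b)\,\1_{\{v\cdot(u_a-u_b)>0\}}\,dv\Big|=0,
\]
and the same relation for $I'_L$ and $q$. So by \eqref{I}, almost surely, for all $(\mathbf x,x)$
and almost all $v$ in the unit disc,
\[
\sum_bd(\eta;\mathbf x,x,b)\,\1_{\{v\cdot(u_a-u_b)>0\}}=0 .
\]
By \eqref{generic} and Lemma \ref{jump}, $d=0$ on $(m+1)$-segments.
\end{proof}

\begin{Cor}\label{mean}
Let $\gamma^L$ be the minimizer of $H_{A/L}$ on $\eta\cap\La$. Then
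$L^{-2}\,\E\,\Phi(\gamma^L)\to2\mu(\varphi)$.
\end{Cor}
\begin{proof}
Let $\psi(\omega;x_0,\dots,x_k)=\1_{[0,1]^2}(x_0)\,\varphi(\omega-x_0;x_1-x_0,\dots,x_k-x_0)$.
Undoing the shift $V$, we see that $|\La'|\int\psi\,q_L\,d\mathcal C_k$ is the expectation of the
sum $\Phi(\gamma^L)$ with weights in $[0,1]$. These weights equal $1$ except for segments starting
within $\sqrt L+1$ of $\partial\La$, which contribute $O(L^{3/2})$. It remains to apply
\eqref{setwise}, Proposition \ref{same} and \eqref{defmu}.
\end{proof}

\section{From one square to the whole sample}

We now prove Theorem \ref{main}. We call a sequence of tours $\gamma_n$ of $X_n$ {\it admissible}
if $|\gamma_n|-T(X_n)=o(n)$.

\begin{Pro}\label{up}
If $\varphi$ satisfies (T), then almost surely every admissible sequence satisfies
$\limsup_n\Phi(\gamma_n)/(2n)\le\mu(\varphi)$.
\end{Pro}
\begin{proof}
Fix $A$ and $L$, and put $\delta=A/L$ and $Z=(T-F_\delta)/\delta\ge0$. For every tour $\gamma$ of a
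finite set $Y$, the definition of $F_\delta$ gives
\begin{equation}\label{Z}
\Phi(\gamma)\le Z(Y)+\delta^{-1}\big(|\gamma|-T(Y)\big).
\end{equation}
Moreover $Z(\eta\cap\La)\le\Phi(\gamma^L)\le KL^2$.

Tile the plane by translates of $\La$, and let $\mathcal Q_n$ be the family of tiles that meet
$\sqrt nD$. There are $n/L^2+O(\sqrt n)$ of them, and all but $O(\sqrt n)$ are contained in
$\sqrt nD$. Almost surely no sample point lies on the boundary of a tile. Let $N_n$ be a Poisson
variable of mean $n$, independent of the $U_i$. Then $\eta_n=\{\sqrt nU_i:i\le N_n\}$ is a Poisson
process of unit intensity on $\sqrt nD$, and $N_n-n=o(n)$ a.s. So, apart from $o(n)$ exceptions,
the tiles $Q\in\mathcal Q_n$ lie in $\sqrt nD$ and satisfy $X_n\cap Q=\eta_n\cap Q$.

Let $\gamma$ be any tour of $X_n$, and let $\gamma_Q$ be the tours given by Lemma \ref{cut} a). We
take the empty tour when $X_n\cap Q=\emptyset$. Then
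$\sum_Q|\gamma_Q|\le|\gamma|+8L\,\#\mathcal Q_n$. Conversely, run twice along the connected union
of the boundaries of the tiles, and attach a shortest tour of each $X_n\cap Q$. This gives
$T(X_n)\le\sum_QT(X_n\cap Q)+9L\,\#\mathcal Q_n$. Hence
\begin{equation}\label{excess}
\sum_{Q\in\mathcal Q_n}\big(|\gamma_Q|-T(X_n\cap Q)\big)\le|\gamma|-T(X_n)+17L\,\#\mathcal Q_n ,
\end{equation}
and every term on the left is non-negative.

A segment of $\gamma$ with $\varphi>0$, starting in $Q$ at distance more than $R$ from
$\partial Q$, is a segment of $\gamma_Q$ with the same value of $\varphi$. We bound the other
segments, and those starting in exceptional tiles, by (T1). With \eqref{Z} and \eqref{excess} we
get, uniformly in $\gamma$,
\[
\Phi(\gamma)\le\sum_{Q\subset\sqrt nD}Z(\eta_n\cap Q)+\frac LA\big(|\gamma|-T(X_n)\big)
+\Big(\frac{17}A+\frac KL\Big)n+o(n).
\]
For each $n$, the terms of the sum are independent, bounded, and distributed as $Z(\eta\cap\La)$.
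By Hoeffding's inequality and the Borel--Cantelli lemma, almost surely every admissible sequence
satisfies
\[
\limsup_n\frac{\Phi(\gamma_n)}n\le\frac{\E\,\Phi(\gamma^L)}{L^2}+\frac{17}A+\frac KL .
\]
Let $L\to\infty$, using Corollary \ref{mean}, and then let $A\to\infty$ through the integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $0\le\varphi\le1$. Write $\nu_n(\varphi)=\Phi(\gamma_n)/(2n)$, so that $\nu_n$
is a probability measure. For large integers $R$ and $M$, let $\chi$ be the indicator function of
\[
\Big\{\max_{j\le k}|y_j|\le R,\ \ \#(\omega\cap B(0,R))\le M\Big\}.
\]
Then $\varphi\chi$ satisfies (T). By Markov's inequality,
\[
\nu_n\Big(\max_{j\le k}|y_j|>R\Big)\le\frac{k|\gamma_n|}{nR}\le\frac{k(C_D+o(1))}R .
\]

Next, let $N_n'$ be a Poisson variable of mean $2n$, independent of the $U_i$. Almost surely, for
large $n$, the set $X_n$ is contained in $\{\sqrt nU_i:i\le N_n'\}$, which is a Poisson process of
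intensity $2$. Consider the number of points $x$ of this process whose disc $B(x,R)$ contains more
than $M$ of its points. It is a sum, over $O(n)$ unit squares, of variables with a finite range of
dependence and bounded fourth moments. By a fourth moment bound and the Borel--Cantelli lemma,
almost surely
\[
\limsup_n\nu_n\big(\#(\omega\cap B(0,R))>M\big)\le2\,\bbP\big(\mbox{Poisson}(2\pi R^2)\ge M\big).
\]

Now $\nu_n(\varphi)\le\nu_n(\varphi\chi)+\nu_n(1-\chi)$. We apply Proposition \ref{up} to
$\varphi\chi$, and let $M\to\infty$ and then $R\to\infty$. This gives
$\limsup\nu_n(\varphi)\le\mu(\varphi)$. The same bound for $1-\varphi$ yields the convergence. Only
countably many null sets have been discarded, and none depends on the tours.

The measure $\mu$ was constructed without reference to $D$. A linear isometry maps a uniform sample
of $D$ to a uniform sample of another convex set of area $1$, and preserves lengths. So it leaves
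$\mu$ invariant.
\end{proof}

\section{Examples}

\subsection{Edge lengths}

Let $\Gamma_n$ be the shortest tour through $n$ independent uniform points of the unit square,
without rescaling. Let $\lambda$ be the law of $|y_1|$ under $\mu$.

\begin{Pro}
The law $\lambda$ has a density bounded by $\pi t$ at each $t>0$, and
$\lambda((t,\infty))\le Ce^{-ct}$. Almost surely,
\[
\sup_{t>0}\Big|\frac1n\#\{e\in\Gamma_n:\sqrt n\,|e|\le t\}-\lambda([0,t])\Big|\to0 .
\]
For every $\alpha>0$,
\[
n^{\alpha/2-1}\sum_{e\in\Gamma_n}|e|^\alpha\longrightarrow\int t^\alpha\,\lambda(dt)\qquad
\mbox{in }L^1 .
\]
\end{Pro}
\begin{proof}
The bound on the density follows from $p\le1$, \eqref{defmu} and \eqref{mecke}. Apply Theorem
\ref{main} to $\1_{\{|y_1|\le t\}}$ for rational $t$. The convergence is uniform in $t$ because the
limit is continuous.

For the other assertions, rescale to the square $\La_0$ of area $n$ and condition on one of the
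points, say $x$. Let $B\subset\La_0$ have area at most $n/2$. The trace on $B$ of the other $n-1$
points has a density with respect to the law of $\eta\cap B$. At a configuration of $j$ points,
this density equals
\[
\frac{\bbP\big(\#(\eta\cap\La_0\setminus B)=n-1-j\big)}{\bbP\big(\#(\eta\cap\La_0)=n-1\big)},
\]
which is bounded by an absolute constant, by Stirling's formula. So Lemma \ref{tail} shows that, for
$r\le\sqrt n/3$, the point $x$ has an edge of length at least $r$ with probability at most
$Ce^{-cr}$. No edge is longer than $\sqrt{2n}$, so this holds for all $r$ after a change of
constants. This gives the tail of $\lambda$. It also reduces the last assertion to Theorem
\ref{main} for the bounded observables $\min(|y_1|,r)^\alpha$.
\end{proof}

For $\alpha=1$ we recover the Beardwood--Halton--Hammersley constant as the mean of $\lambda$. For
$\alpha=2$ we find that $\sum_{e\in\Gamma_n}|e|^2$ converges to a positive constant, which is the
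analogue for the tour of the result of \cite{AS1} on the minimal spanning tree. For $\alpha\ne1$
the tour does not minimize the sum being computed, so this sum is not one of the power-weighted
functionals covered by subadditivity.

\subsection{Angles and neighbour ranks}

The angle between $y_1$ and $y_2-y_1$ is an observable. So the empirical distribution of the
turning angles converges almost surely. Its limit is absolutely continuous, again because $p\le1$.

Let $\varphi_j$ be the indicator that $y_1$ is the $j$-th nearest point to $0$ in
$\omega\setminus\{0\}$. Then $\varphi_j\1_{\{|y_1|\le R\}}$ is an observable, and
$\limsup\nu_n(|y_1|>R)=O(1/R)$. Hence the proportion of steps of the tour that lead to a $j$-th
nearest neighbour converges almost surely to $\mu(\varphi_j)$, and these numbers add up to $1$.

Both conclusions, and the convergence of the histogram of edge lengths, hold with the same limits
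for the output of any algorithm whose relative error tends to zero.

\begin{Rq}
Theorem \ref{main} describes the strand of the tour through the root, jointly with the whole cloud.
We do not prove that this strand is a deterministic function of the cloud, or that it visits every
point of the cloud. If it does not, the joint law of different strands is left undetermined. The
argument of Part 3 needs the perimeter of a square to be of the order of the square root of its
area, and the question remains open in dimension three and higher.
\end{Rq}

\end{document}
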